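\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\sk}{\mathsf k}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ts}{\tilde s}
\newcommand{\tx}{\tilde x}
\newcommand{\tz}{\tilde z}
\newcommand{\ttt}{\tilde t}
\newcommand{\txi}{\tilde\xi}
\newcommand{\tze}{\tilde\zeta}
\newcommand{\tsi}{\tilde\sigma}

\title[Global existence in any dimension]{Global existence for energy critical waves in domains of arbitrary dimension}
\author{Claude}
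\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the defocusing energy critical wave equation with Dirichlet boundary conditions is globally well posed in $H^1_0(\Omega)\times L^2(\Omega)$, for every smooth bounded domain $\Omega\subset\R^n$ and every $n\ge3$. The proof rests on a new spectral projector estimate, which holds without loss for some exponents below $2n/(n-2)$ and requires no assumption on the curvature of the boundary.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$, $n\ge 3$, be a smooth bounded domain and $\Delta_D$ its Dirichlet Laplacian. Set $2^*=\frac{2n}{n-2}$, $\mu=\frac4{n-2}$ and $f(u)=|u|^\mu u$. We study real solutions of
\begin{equation}\label{NLW}
\begin{gathered}
(\partial_t^2-\Delta)u+f(u)=0\quad\text{in }\R\times\Omega,\\
(u,\partial_tu)|_{t=0}=(u_0,u_1),\qquad u|_{\R\times\partial\Omega}=0,
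\end{gathered}
\end{equation}
whose energy is
\[
E(u)=\int_\Omega e(u)\,dx,\qquad e(u)=\frac{|\partial_tu|^2+|\nabla u|^2}2+\frac{|u|^{2^*}}{2^*}.
\]
Burq, Lebeau and Planchon \cite{BLP} solved this problem globally for $n=3$. We remove the restriction on the dimension.

\begin{thm}\label{th1}
For every $n\ge3$ there are finite exponents $\tilde p,\tilde q>2$, with $\frac n{\tilde q}+\frac1{\tilde p}=\frac{n-2}2$, for which the following holds. For any $\Omega$ as above and any $(u_0,u_1)\in H^1_0(\Omega)\times L^2(\Omega)$, equation \eqref{NLW} has a unique solution
\[
u\in C^0(\R;H^1_0(\Omega))\cap C^1(\R;L^2(\Omega))
\]
which belongs to $L^{\tilde q}(\Omega;L^{\tilde p}(I))$ for all bounded intervals $I$. Its energy is constant, and it depends continuously on the data in the energy space, locally uniformly in time.
\end{thm}

\begin{rem}
In $\R^n$, global existence goes back to Struwe \cite{St}, Grillakis \cite{Gr} and Shatah--Struwe \cite{ShSt}. For $n=3$, convex obstacles were treated by Smith and Sogge \cite{SS95} and Neumann conditions by Burq and Planchon \cite{BP}; see Lafontaine and Laurent \cite{LL} for recent work on scattering. In higher dimensions, Blair, Smith and Sogge \cite{BSS} obtained local existence, and global existence for small data, when $n=4$. Ivanovici, Lebeau and Planchon \cite{ILP} treated the Friedlander model of a convex domain for $3\le n\le6$, and the underlying dispersive estimate was extended to all strictly convex domains in \cite{ILLP}. For general domains, as far as we know, the large data problem was open for every $n\ge4$, and even the local problem was open for $n\ge5$.
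\end{rem}

\begin{rem}
The obstacle is linear. As in \cite{BLP}, we derive Strichartz estimates from bounds for the spectral projector, and we need these without loss in $L^q$ for some $q<2^*$. The range $q\geq 4$ of Smith and Sogge \cite{SS07} contains no such $q$ when $n\ge4$. Theorem~\ref{th2} below supplies one in every dimension.
\end{rem}

\begin{rem}
We do not reach the full range $q\ge\frac{6n+4}{3n-4}$ conjectured in \cite{SS07} for the projector. We do not treat Neumann conditions, and we do not bound the space-time norm of $u$ by a function of its energy.
\end{rem}

We write $H^\gamma_D$ for the Sobolev scale of $\Delta_D$, $\cH^\gamma=H^\gamma_D\times H^{\gamma-1}_D$ and $u[t]=(u,\partial_tu)(t)$. The space $L^a_xL^b_t$ is $L^a(\Omega;L^b(I))$, where $I$ is an interval of length at most $1$. Sections \ref{s2} and \ref{s3} deduce Theorem~\ref{th1} from Theorem~\ref{th2}. The latter is proved in Section~\ref{s4}, which has its own notation.

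\section{Local existence}\label{s2}
Let $\Pi_\lambda=1_{[\lambda,\lambda+1)}(\sqrt{-\Delta_D})$, $\lambda\geq0$, and consider the estimate
\begin{equation}\label{proj}
\|\Pi_\lambda u\|_{L^q(\Omega)}\le C(1+\lambda)^{n(\frac12-\frac1q)-\frac12}\|u\|_{L^2(\Omega)}.
\end{equation}

\begin{thmA}[Sogge \cite{So} for $q=\infty$, Smith--Sogge \cite{SS07}]
Estimate \eqref{proj} holds for $5\le q\le\infty$ if $n=3$, and for $4\le q\le\infty$ if $n\ge4$.
\end{thmA}

We shall only use the case $q=\infty$. Our linear result is the following.

\begin{thm}\label{th2}
For every $n\ge3$ there is $q_n\in(2,2^*)$ such that \eqref{proj} holds for all $q>q_n$ and all smooth bounded domains $\Omega\subset\R^n$.
\end{thm}

We use it in norms where the time integration comes first. Such norms were applied to nonlinear waves in $\R^3$ by Beceanu and Goldberg \cite{BG}.

\begin{prop}\label{hom}
If $q_n<a<\infty$, $2\le b<\infty$ and $\gamma=\frac n2-\frac na-\frac1b$, then
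$\|e^{it\sqrt{-\Delta_D}}g\|_{L^a_xL^b_t}\lesssim\|g\|_{H^\gamma_D}$.
\end{prop}
\begin{proof}
This is the argument of \cite{MSS,BLP}. Let $J$ be the integer part of $\sqrt{-\Delta_D}$, so that $e^{itJ}g=\sum_ke^{itk}\Pi_kg$. Sobolev embedding on the circle, Plancherel's formula and Minkowski's inequality give
\[
\|e^{itJ}g\|^2_{L^a_xL^b_t}\lesssim\sum_k(1+k)^{1-2/b}\|\Pi_kg\|_{L^a}^2\lesssim\|g\|_{H^\gamma_D}^2 .
\]
Since $\sqrt{-\Delta_D}-J$ is bounded on $H^\gamma_D$, Duhamel's formula concludes.
\end{proof}

Fix $q\in(q_n,2^*)$ close to $2^*$, and define $p,\tilde p,\tilde q$ by
\[
\frac nq+\frac1p=\frac{n-1}2,\qquad \frac\mu{\tilde q}=1-\frac2q,\qquad\frac\mu{\tilde p}=1-\frac2p .
\]
Then $2<p<\tilde p<\infty$, $\tilde q>2^*$ and $\frac n{\tilde q}+\frac1{\tilde p}=\frac{n-2}2$. With $Y=L^q_xL^p_t$, $Y'=L^{q'}_xL^{p'}_t$ and $S=L^{\tilde q}_xL^{\tilde p}_t\subset Y$, H\"older's inequality reads
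\begin{equation}\label{lip}
\|f(u)-f(v)\|_{Y'}\lesssim(\|u\|_S+\|v\|_S)^\mu\|u-v\|_Y .
\end{equation}
We measure regularity with the heat flow, as in \cite{IP}. For $\lambda\in2^{\mathbb Z/2}$ let $S_\lambda=e^{\Delta_D/\lambda^2}$, $R_\lambda=1-S_\lambda$ and $w_\lambda=S_\lambda R_\lambda w$. Then $S_\lambda w=\sum_{\lambda'\le\lambda}w_{\lambda'}$. The heat kernel satisfies the classical bound
\[
|p_\tau(x,y)|+\sqrt\tau\,|\nabla p_\tau(x,y)|\lesssim\tau^{-n/2}e^{-c|x-y|^2/\tau},
\]
so $S_\lambda$ and $\lambda^{-1}\nabla S_\lambda$ are uniformly bounded on all our mixed spaces. Set
\[
\|w\|_X^2=\sum_\lambda\lambda\|R_\lambda w\|_Y^2,\qquad\|F\|_N^2=\sum_\lambda\lambda\|R_\lambda F\|_{Y'}^2 .
\]

\begin{prop}\label{inh}
Let $w$ solve $(\partial_t^2-\Delta_D)w=F$ on $I$, let $t_1\in I$, and put $M=\|w[t_1]\|_{\cH^1}+\|F\|_N$. Then
\begin{gather}
\|w\|_Y+\|w[\cdot]\|_{C^0\cH^{1/2}}\lesssim\|w[t_1]\|_{\cH^{1/2}}+\|F\|_{Y'},\label{half}\\
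\|w\|_X+\|w\|_S+\|w[\cdot]\|_{C^0\cH^1}\lesssim M.\label{one}
\end{gather}
There is $\vartheta>0$ such that, if $\|w_\lambda\|_{L^\infty_{t,x}}\le\epsilon\lambda^{\frac{n-2}2}$ for $\lambda\ge\lambda_0$, then
\begin{equation}\label{refined}
\Big\|\sum_{\lambda\ge\lambda_0}w_\lambda\Big\|_S\lesssim\epsilon^\vartheta M^{1-\vartheta}.
\end{equation}
Finally,
\begin{equation}\label{nonlin}
\|f(u)\|_N\lesssim\|u\|_S^\mu\|u\|_X .
\end{equation}
\end{prop}
\begin{proof}
Proposition \ref{hom} and its dual give \eqref{half} with the Duhamel integral taken over all of $I$. The argument of Christ and Kiselev \cite{CK} gives the retarded version, as follows. Let $r=\max(p',q')<2$. For disjoint intervals $J$ we have
\[
\sum\|1_JF\|_{Y'}^r\le\|F\|_{Y'}^r,\qquad \Big\|\sum1_Jw_J\Big\|^2_{L^a_xL^b_t}\le\sum\|w_J\|_{L^a_xL^b_t}^2\quad(a,b\ge2).
\]
Bisect $I$ repeatedly into intervals on which $F$ has equal norms. The $j$-th generation of the resulting Whitney decomposition of $\{s<t\}$ contributes $O(2^{j/2-j/r})\|F\|_{Y'}$, which is summable.

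Let $c_\lambda=\lambda^{1/2}(\|R_\lambda w[t_1]\|_{\cH^{1/2}}+\|R_\lambda F\|_{Y'})$, so that $\|c\|_{\ell^2}\lesssim M$. Applying \eqref{half} to $R_\lambda w$ bounds the first and third terms of \eqref{one}. For $\gamma\geq\frac12$, the operator $S_\lambda:H_D^{1/2}\to H_D^\gamma$ has norm $O(\lambda^{\gamma-1/2})$. The same proof therefore gives
\begin{equation}\label{pieces}
\|w_\lambda\|_{L^a_xL^b_t}\lesssim\lambda^{\frac{n-2}2-\frac na-\frac1b}c_\lambda
\end{equation}
for $(a,b)$ near $(\tilde q,\tilde p)$. By real interpolation in $x$, bounds $\|w_\lambda\|_{L^a_xL^{\tilde p}_t}\le\lambda^{n/\tilde q-n/a}d_\lambda$ for one value of $a$ on each side of $\tilde q$ imply $\|\sum w_\lambda\|_S\lesssim\|d\|_{\ell^{\tilde q}}$. Taking $d_\lambda=Cc_\lambda$ completes \eqref{one}. For \eqref{refined}, H\"older's inequality between $L^\infty$ and \eqref{pieces}, used with the exponents $((1-\vartheta)a,(1-\vartheta)\tilde p)$, allows $d_\lambda=C\epsilon^\vartheta c_\lambda^{1-\vartheta}$. We choose $\vartheta$ so small that $(1-\vartheta)\tilde q\ge2$.

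If $g$ vanishes on $\partial\Omega$, then $R_\lambda g=-\int_0^{\lambda^{-2}}e^{\tau\Delta_D}\Delta g\,d\tau$, and hence $\|R_\lambda g\|_{Y'}\lesssim\lambda^{-1}\|\nabla g\|_{Y'}$. We use this for $g=f(S_\lambda u)$, and \eqref{lip} for $f(u)-f(S_\lambda u)$. This gives
\[
\|R_\lambda f(u)\|_{Y'}\lesssim\|u\|_S^\mu\sum_{\lambda'\le\lambda}\frac{\lambda'}{\lambda}\|R_{\lambda'}u\|_Y ,
\]
and \eqref{nonlin} follows by Schur's test.
\end{proof}

\begin{cor}\label{local}
Equation \eqref{NLW} is locally well posed in $\cH^1$. Solutions are unique in $C^0\cH^1\cap S$, belong to $X$ and conserve the energy. On compact subintervals of its lifespan, $u$ is the limit in $C^0\cH^1$ of solutions $u_j\in C^0\cH^2$ of the equations with nonlinearity $f_j(u)=\min(|u|,j)^\mu u$.
\end{cor}
\begin{proof}
The $X\cap S$ norm of the linear solution tends to $0$ with $|I|$, uniformly for data in a compact set. By \eqref{lip}--\eqref{one} and \eqref{nonlin}, the Duhamel map preserves a small ball of $X\cap S$ and contracts it for the distance of $Y$, for which the ball is complete. Uniqueness follows from \eqref{lip} and \eqref{half} on short intervals.

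The same construction applies uniformly to $f_j$. Take $\cH^2$ data converging in $\cH^1$. Since $f_j$ is Lipschitz, the solutions $u_j$ lie in $C^0\cH^2$ and conserve their energies. By \eqref{half} they converge to $u$ in $C^0\cH^{1/2}$. Lower semicontinuity gives $E(u(t))\le E(u(0))$, and reversing time gives equality. If $t_j\to t$, then $u_j[t_j]$ tends weakly to $u[t]$ with convergence of the energies, hence strongly. Thus $u_j\to u$ in $C^0\cH^1$. The same reasoning proves continuity with respect to the data. Both statements extend to compact subintervals by iteration.
\end{proof}

\section{Global existence}\label{s3}
Suppose that the forward lifespan of $u$ is finite, and translate time so that it ends at $t=0$. We first show that the $L^{2^*}$ norm of $u(t)$ is small on small balls. Estimate \eqref{refined} then turns this into a bound in $S$.

\subsection{The $L^{2^*}$ estimate}
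We follow \cite{St,Gr,ShSt}, and treat the boundary as in \cite{BLP}. The identities below are written for $u_j$ and passed to the limit by Corollary~\ref{local}, boundary terms being estimated before the limit is taken.

\subsubsection{The normal derivative}
Let $Z$ be a smooth vector field equal to the exterior normal $\nu$ on $\partial\Omega$. Multiplying the equation by $Z\cdot\nabla u$ produces the boundary term $\frac12|\partial_\nu u|^2$, and all other terms are bounded by the energy. Hence
\begin{equation}\label{trace}
\int_I\int_{\partial\Omega}|\partial_\nu u|^2\lesssim E(u),\qquad|I|\le1 .
\end{equation}

\subsubsection{The flux}
Fix a point of $\overline\Omega$, taken as the origin, and let $E(t,r)=\int_{\Omega\cap\{|x|<r\}}e(u)(t)$. Since $\partial_te=\operatorname{div}(\partial_tu\nabla u)$ and $\partial_tu$ vanishes on the boundary, $t\mapsto E(t,r+|t|)$ is nonincreasing for each $r\ge0$. Let $e_0$ be the limit of $E(t,|t|)$ as $t\to0^-$. For $t_1\le t<0$,
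\begin{equation}\label{annulus}
\int_{|t|<|x|<r+|t|}e(u)(t)\le E(t_1,r+|t_1|)-e_0 .
\end{equation}
The right side is as small as we wish if we choose first $t_1$ and then $r$.

\subsubsection{Non concentration}
\begin{prop}\label{nonconc}
For every $\epsilon>0$ there are $r>0$ and $t_1<0$ such that $\|u(t)\|_{L^{2^*}(\Omega\cap B(x,r))}\le\epsilon$ for all $x\in\overline\Omega$ and $t_1\le t<0$.
\end{prop}
\begin{proof}
By \eqref{annulus} and compactness, it suffices to show that $\int_{|x|<|t|}|u|^{2^*}\to0$. Put $G=|u|^{2^*}/2^*$, $c=\frac{n-1}2$, $v=x\cdot\nabla u+cu$ and
\[
Q=te(u)+v\,\partial_tu,\qquad P=(t\partial_tu+v)\nabla u+x\Big(\frac{|\partial_tu|^2-|\nabla u|^2}2-G\Big).
\]
The multiplier $t\partial_tu+v$ gives $\partial_tQ-\operatorname{div}P=-\frac2{n-2}G\le0$. We integrate this over $(t,0)\times\Omega$ against $\chi(|x|/|t|)$, where $\chi\ge0$ equals $1$ on $[0,1]$ and vanishes beyond $2$.

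The term at the upper time tends to $0$. By \eqref{annulus} and H\"older's inequality, the integral of $e(u)+u^2/t^2$ over $|t|<|x|<2|t|$ tends to $0$, so the derivatives of $\chi$ contribute $o(|t|)$. On $\partial\Omega$ we have $P\cdot\nu=\frac12(x\cdot\nu)|\partial_\nu u|^2$. This term is absent for small $t$ if the origin is an interior point. Otherwise $x\cdot\nu=O(|x|^2)$, and it contributes $O(t^2)$ by \eqref{trace}. Therefore $-\int\chi Q(t)\le o(|t|)$.

On the other hand $-Q\ge|t|(G+\frac12|\nabla u|^2)-v^2/(2|t|)$, and
\[
\int\chi v^2=\int\chi|x\cdot\nabla u|^2+c(c-n)\int\chi u^2-c\int(x\cdot\nabla\chi)u^2\le t^2\int\chi|\nabla u|^2+o(t^2).
\]
Hence $\int\chi G\to0$.
\end{proof}

\subsection{Global existence}
Let $\epsilon>0$. Proposition \ref{nonconc} and the Gaussian bound provide $\lambda_0$ such that $\|u_\lambda(t)\|_{L^\infty}\le C\epsilon\lambda^{(n-2)/2}$ for $\lambda\ge\lambda_0$ and $t$ near $0$. The sum of the remaining pieces is bounded in $L^\infty$ in terms of $\lambda_0$ and $E=E(u)$. On $I=[t_1,t]$, with $t_1<t<0$ and $t_1$ near $0$, Proposition~\ref{inh} gives
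\[
M\le C\sqrt E+C\|u\|_S^\mu M,\qquad\|u\|_S\le C\epsilon^\vartheta M^{1-\vartheta}+C(\lambda_0,E)|t_1|^{1/\tilde p},
\]
where $M=\|u[t_1]\|_{\cH^1}+\|f(u)\|_N<\infty$. Fix $\eta>0$ with $C\eta^\mu\le\frac12$, and choose $\epsilon$ and then $|t_1|$ small. The bound $\|u\|_S\le\eta$ then implies $M\le2C\sqrt E$ and $\|u\|_S\le\eta/2$. By continuity these bounds hold for all $t<0$. Thus $f(u)\in N$ on $[t_1,0)$, and $u[t]$ has a limit in $\cH^1$ by \eqref{one}. Corollary~\ref{local} continues $u$ beyond $t=0$, a contradiction. Negative times are symmetric, and Theorem~\ref{th1} follows.

\section{The spectral projector estimate}\label{s4}
We first outline the proof of Theorem~\ref{th2}. We estimate level sets by the $TT^*$ method. The task is to show that waves close to glancing disperse in the $n-2$ remaining tangential directions, however often they are reflected. A further gain comes from the small angle of incidence, as in \cite{SS07}.

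The curvature may vanish or change sign. We therefore divide phase space into a small number of classes, in each of which the curvature and its derivatives along boundary geodesics are nearly constant. As in Thom's lemma on polynomials, the curvature is then nearly constant \emph{along} any ray that joins two points of the same class. On such a ray we construct almost conserved quantities. They form a finite order version of Melrose's normal form \cite{Me}. They are quantized as operators tangent to the boundary, as in \cite{MS}, and are used like commuting vector fields.

Put $h=1/\lambda$, $d=n-2$ and $q_0=\frac{2(n+1)}{n-1}$. Let $u=\Pi_\lambda u$ with $\|u\|=1$, where $\|\cdot\|$ is the $L^2$ norm. We use the standard semiclassical calculus \cite{Zw}. We fix a large integer $m$ and introduce a small parameter $\alpha$, with
\[
\alpha\ge h^{1/2},\qquad\eps=\alpha^{1/m^2}.
\]
It suffices to prove our bounds along some subsequence of any sequence of parameters with $\alpha\to0$. We write $A\lessapprox B$ for $A\le\alpha^{-o(1)}B$, and $A\lll B$ if $A\lesssim\alpha^cB$ for some $c>0$. Along a subsequence, either $A\lll B$ or $B\lessapprox A$. Exponents denoted by $C$ depend only on $n$.

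\subsection{Reduction to a kernel estimate}
In normal coordinates $(x,y)$, with $x\geq 0$ and $y=(y_1,y')\in\R\times\R^d$, the operator $-h^2\Delta-1$ has principal symbol $\xi^2+\rho(x,y,\eta)$. Here $\rho+1$ is a positive definite quadratic form in $\eta$. Let $\psi\in C_0^\infty(\R)$ equal $1$ near $0$, and let $\chi(y)$ run over a partition of unity on $\partial\Omega$. Set
\[
\Gamma=\chi(y)\psi(x/\theta^2)\psi(\rho/\theta^2),\qquad h^{1/8}\le\theta\ll1 .
\]
We denote by $\Op$ the left quantization in $y$.

\begin{lem}\label{crude}
We have $\|u-\sum_\chi\Op(\Gamma)u\|_{L^{q_0}}\lesssim\theta^{-C}h^{-1/q_0}$.
\end{lem}
\begin{proof}
The Stein--Tomas theorem gives, on $\R^n$,
\begin{equation}\label{ST}
\|v\|_{L^{q_0}}\lesssim h^{-1/q_0}\big(\|v\|+h^{-1}\|(h^2\Delta+1)v\|\big).
\end{equation}
The function to be estimated is a sum of $(1-\psi(x/\theta^2))u$ and of terms $\Op(\Gamma_\pm)u$, where $x\lesssim\theta^2$ and $\pm\rho\gtrsim\theta^2$ on the support of $\Gamma_\pm$. Each of these functions $v$ vanishes on the boundary and satisfies $\|(h^2\Delta+1)v\|\lesssim h\theta^{-C}$. The first is covered by \eqref{ST}. For $\Gamma_+$, G\aa rding's inequality gives $\|v\|_{H^1}\lesssim\theta^{-C}$, and $H^1\subset L^{q_0}$.

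For $\Gamma_-$, let $M=\theta^2g(-\rho/\theta^2)$, where $g$ is smooth and positive, $g(t)=t$ for $t\ge c$, and $g$ is constant for $t\le c/2$, with $c$ small. Then $M^w\gtrsim\theta^2$, $\|\partial_xM^w\|\lesssim1$, and $(h^2\partial_x^2+M^w)v=O(h\theta^{-C})$ in $L^2(x>0)$. Continue $v$ to $x<0$ by solving $(h^2\partial_x^2+M^w)v=0$ with the same Cauchy data. The energy inequality for $\|h\partial_xv\|^2+\langle M^wv,v\rangle$ bounds this quantity by $\theta^{-C}$ for $|x|\lesssim\theta^2$. Let $\tilde\Gamma$ be a cutoff at scale $\theta^2$, equal to $1$ near the support of $\Gamma_-$ and supported where $M=-\rho$ and $|x|\lesssim\theta^2$. Then \eqref{ST} applies to $\Op(\tilde\Gamma)v$, which equals $v+O(h^\infty)$ in $\Omega$.
\end{proof}

After a further fixed partition of unity and a linear change of $y$, we may assume that $\Gamma$ is supported well inside a small neighborhood $\mathcal U$ of the point $x=0$, $y=0$, $\eta=(1,0)$, and that $\rho(0,0,\eta)=|\eta|^2-1$. Modify $\rho$ outside $\mathcal U$ so that
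\[
\rho-2(\eta_1-1)\in C_0^\infty,\qquad\partial_{\eta_1}\rho\ge1 .
\]
Let $P=h^2D_x^2+\rho^w$ on $\{x>0\}$, with Dirichlet conditions, and let $U(t)=e^{-itP/h}$. A fixed tangential cutoff $v$ of $u$ satisfies
\[
\Op(\Gamma)u=\Op(\Gamma)v+O(h^\infty),\qquad\|v\|+h^{-1}\|Pv\|\lesssim1 .
\]

Let $\kappa_j=H_\rho^j\partial_x\rho$, where $H_\rho$ is the Hamilton field in $(y,\eta)$. A bounded interval is covered by $O(\eps^{-1}\log\frac1\alpha)$ intervals $J$ of length comparable to $\alpha+\eps\operatorname{dist}(J,0)$. Hence, if $\theta\ge\alpha^{1/4}$, we can write $\Gamma$ as a sum of $\lessapprox\eps^{-m}=\alpha^{-1/m}$ symbols $\omega$ with
\begin{equation}\label{symb}
|\partial^\gamma\omega|\lesssim\alpha^{-|\gamma|},\qquad\operatorname{supp}\omega\subset\mathcal U\cap\{x+|\rho|\lesssim\theta^2\},
\end{equation}
\begin{equation}\label{class}
|\kappa_j(\mathbf p)-\kappa_j(\mathbf p')|\lesssim\eps|\kappa_j(\mathbf p)|+\alpha\qquad(\mathbf p,\mathbf p'\in\operatorname{supp}\omega,\ 0\le j<m).
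\end{equation}
The operator $A=\Op(\omega)$ is uniformly bounded on $L^2$, because $\alpha\ge h^{1/2}$.

\begin{prop}\label{kernel}
Let $\theta\ge\alpha^{1/4}$ and $h\alpha^{-2}\lesssim T\lesssim\alpha^{1/m}$, and let $\omega$ satisfy \eqref{symb}. Assume either that $\theta\lll1$ and \eqref{class} holds, or that $T\le\alpha$. Let $K=\int\phi(\pm t/T)U(t)\,dt$, with $\phi$ in a bounded subset of $C_0^\infty((\frac12,2))$. Then
\[
\|AKA^*\|_{L^1\to L^\infty}\lessapprox\eps^{-C}h^{1-n}\alpha^d\theta .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $\theta=\alpha^{c_0}$ with $0<c_0\le\frac14$, and $T_0=\alpha^{1/m}$. Let $M(r)\ge(1+r^2)^{-1}$ be a function whose Fourier transform is supported in $[-1,1]$ and smooth up to $0$ on either side. A multiple of the convolution of $(1+r^2)^{-1}$ with a nonnegative band-limited Schwartz function will do. Then $|\langle v,g\rangle|^2\lesssim\langle M(T_0P/h)g,g\rangle$ for all $g$.

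Write $T_0M(T_0P/h)$ as an integral of $U(t)$. The part $|t|\lesssim h\alpha^{-2}$ has $L^2$ norm $O(h\alpha^{-2})$. To the remaining dyadic parts $|t|\sim T$ we apply Proposition~\ref{kernel}, with $\alpha$ replaced by
\[
\alpha_T=\min\big(\alpha,\max(T,\sqrt{h/T})\big).
\]
This is allowed, since $T\le\alpha_T$ whenever $\alpha_T<\alpha$. For large $m$, the sum of the resulting bounds is $O(h^{1-n}\alpha^{d-C/m}\theta)$. Let $\mathcal E=\{|Av|>\tau\}$ and $g=A^*(1_{\mathcal E}\operatorname{sgn}Av)$. We obtain
\[
\tau^2|\mathcal E|^2\lesssim\alpha^{-C/m}\big(h\alpha^{-2}|\mathcal E|+h^{1-n}\alpha^{d+c_0}|\mathcal E|^2\big).
\]
Put $B=\alpha^{-(d+c_0)/2}$. If $\tau\ge\alpha^{-C/m}h^{(1-n)/2}B^{-1}$ with $C$ large, the last term is absorbed. We sum over $\omega$, and apply Chebyshev's inequality to the remainder in Lemma~\ref{crude}. This gives
\[
\big|\{|u|>\alpha^{-C/m}h^{\frac{1-n}2}B^{-1}\}\big|\lesssim h^n\big(\alpha^{-d-2-c_0-C/m}+\alpha^{-Cc_0-(d+c_0)q_0/2}\big).
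\]
Since $dq_0/2=d(d+3)/(d+1)<d+2$, the first term dominates once $c_0$ is fixed small enough, depending only on $n$. Set
\[
q_n=\frac{2(d+2+c_0)}{d+c_0}<\frac{2(d+2)}d=2^* .
\]
As $m$ is arbitrary, we have shown that for each $q>q_n$
\[
\big|\{|u|>h^{\frac{1-n}2}B^{-1}\}\big|\lesssim h^nB^{q}
\]
when $1\le B\le h^{-(d+c_0)/4}$. For larger $B$ this follows from $\|u\|=1$, because then $B^{q_n-2}\ge h^{-1}$. By Theorem A, $|u|\lesssim h^{(1-n)/2}$. Summing over dyadic $B$ gives \eqref{proj} for all $q>q_n$.
\end{proof}

It remains to prove Proposition~\ref{kernel}.

\subsection{Wave packets}
We begin with a smoothing estimate of Kato type.

\begin{lem}\label{kato}
Let $h/\alpha\lesssim\ell\lesssim1$ and $\Lambda_c=\langle(y_1-c)/\ell\rangle$. Suppose that $(hD_t+P)v=h(F_1+F_2)$, with Dirichlet conditions and zero initial data. Then, for all $c,c'$,
\[
\|v\|_{L^\infty_tL^2}+\ell^{-1/2}\|\Lambda_c^{-1}v\|_{L^2_tL^2}\lesssim\|F_1\|_{L^1_tL^2}+\ell^{1/2}\|\Lambda_{c'}F_2\|_{L^2_tL^2}.
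\]
The same holds for $\rho^w$, with $x$ frozen, in place of $P$.
\end{lem}
\begin{proof}
Let $W_c=\arctan((y_1-c)/\ell)$. By the symbolic calculus,
\[
\Lambda_c\tfrac{i\ell}h[P,W_c]\Lambda_c=(\partial_{\eta_1}\rho)^w+O(h/\ell)\ge\tfrac12 .
\]
Now integrate the time derivatives of $\|v\|^2$ and $\langle(W_c+W_{c'})v,v\rangle$.
\end{proof}

By taking adjoints we may consider positive times only. At the cost of a factor $\eps^{-1}$, and after changing $T$ by a bounded factor, we may assume that
\[
K=\int\phi\Big(\frac{T-t}{\eps T}\Big)U(t)\,dt,\qquad\phi\in C_0^\infty((-1,1)).
\]
Then $KP=\frac h{\eps T}K'$, where $K'$ has the same form. Moreover $iKf$ is the value at $t=0$ of the solution with source $\phi((t+T)/\eps T)f$. Applying Lemma~\ref{kato} to this solution and to its time derivative gives
\begin{equation}\label{pair}
|\langle Kf,f'\rangle|\lesssim\ell\,\|\Lambda_cf\|\,\|\Lambda_{c'}f'\| .
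\end{equation}

Fix a source point $(x_0,y^0)$, with $y^0=0$ after a translation, and a target point $(x_1,y^1)$. The kernel to be estimated is $\langle K(\delta_{x_0}\otimes k),\delta_{x_1}\otimes k'\rangle$, where
\[
k(y)=(2\pi h)^{1-n}\int e^{i(y-y^0)\cdot\eta/h}\,\bar\omega(x_0,y^0,\eta)\,d\eta
\]
and $k'$ is defined likewise. A Dirac mass can always be replaced by $L^2$ functions. Indeed
\begin{equation}\label{dirac}
\delta_{x_i}\otimes g=(1+P-\rho^w)(e\otimes g),\qquad e=(1+h^2D_x^2)^{-1}\delta_{x_i},
\end{equation}
where $e$ has norm $O(h^{-1/2})$ and decays exponentially at scale $h$ away from $x_i$. The factor $P$ is absorbed by $K$.

In view of \eqref{pair} and \eqref{dirac}, the natural size of all terms below is $h^{1-n}\alpha^{O(1)}$. We call a term \emph{negligible} if it is $O(\alpha^Nh^{1-n})$ for every $N$. There will be $O(\alpha^{-C})$ terms. So we need only consider those exceeding $\alpha^Nh^{1-n}$ for one large $N$, and we call these \emph{active}. Any bound proved for all non-negligible sequences of terms holds uniformly for the active ones.

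\subsubsection{Coordinates and scales}
Put $\sigma=\rho(x_0,y,\eta)$. Each trajectory of $H_\sigma$ crosses $\{y_1=0\}$ exactly once. Let $s$ be the time elapsed since the crossing, and $(z,\zeta)$ the value of $(y',\eta')$ at the crossing. Then $(s,\sigma,z,\zeta)$ are global symplectic coordinates. The change of variables and its inverse have bounded derivatives of every positive order. The fibre over $y^0$ is $\{s=0,\ z=0\}$.

Cut $k$ smoothly into pieces $k_a$, with frequencies in cubes of side $\alpha$ centered at points $\eta_a$. Cut each $k_a$ further into pieces $g_a=\psi_a(\sigma^w)k_a$, where $\psi_a$ is a bump of width $\alpha\Theta$ centered at $\sigma_a$, and $\Theta$ is a dyadic number with
\begin{equation}\label{Theta}
\Theta\sim\frac\alpha\eps+|\sigma_a|^{1/2}+\max_{j<m}T^{j+1}|\kappa_j(x_0,y^0,\eta_a)| .
\end{equation}
All powers of $(\sigma^w-\sigma(y^0,\eta_a))/\alpha$ are bounded on $k_a$. So we may discard the part of $k_a$ on which $|\sigma^w-\sigma(y^0,\eta_a)|\geq\alpha/\eps$. Then $\Theta\lesssim\theta+T$, and there are $O(\log\frac1\alpha)$ values of $\Theta$. We fix one of them. We decompose $k'$ in the same way into pieces $g_b=\psi_b(\sigma^w)k'_b$, all of width $\alpha\Theta$. The \emph{center} of $g_a$ has the coordinates $s,z,\zeta$ of $(y^0,\eta_a)$, together with $\sigma=\sigma_a$ and $x=x_0$. The center of $g_b$ is defined likewise.

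Let $\zeta_*$ be the $\zeta$ coordinate of one of the $g_a$, which we call the base. Normalize the variables by
\[
\ttt=\frac tT,\quad\ts=\frac sT,\quad\tx=\frac{x-x_0}{\Theta T},\quad\tz=\frac z{\Theta T},\quad\tsi=\frac\sigma{\Theta^2},\quad\txi=\frac\xi\Theta,\quad\tze=\frac{\zeta-\zeta_*}\Theta .
\]
The same letters denote their Weyl quantizations. Set
\[
\hbar=\frac h{\Theta^2T},\qquad\varrho=\frac\alpha\Theta,\qquad\ell=\frac h{\alpha\Theta},\qquad\nu=\min\Big(1,\frac\theta\Theta\Big).
\]
Then
\[
\hbar\lesssim\varrho^2,\qquad\alpha\lesssim\varrho\lesssim\eps,\qquad\varrho/\eps\lesssim\nu^2,\qquad\ell/T=\hbar/\varrho .
\]
Moreover, either $\nu\sim1$ or $T\gtrsim\Theta\ge\theta$. Since $x_i\lesssim\theta^2$, it follows that
\begin{equation}\label{height}
\nu\sim1\qquad\text{or}\qquad x_0,x_1\lesssim\nu\,\Theta T .
\end{equation}

Let $\Psi$ denote the tangential operators, and their symbols, whose symbols are bounded with all derivatives in $(x,y,\eta)$. Let $\sk(\ts)$ be the polynomial of degree less than $m$ with
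\[
\sk^{(j)}(0)=T^{j+1}\Theta^{-1}\kappa_j\quad\text{evaluated at }x=x_0,\ (s,\sigma,z,\zeta)=(0,0,0,\zeta_*).
\]
Its coefficients are $O(1)$ by \eqref{Theta}. Since $T^m\lesssim\Theta$, Taylor's formula gives
\begin{equation}\label{taylor}
\Theta^{-2}\rho=\tsi(1+e_0)+\tx\Big(\sk(\ts)+T\big(\ts^me_1+\tx e_2+\tz\cdot e_3+\tze\cdot e_4\big)\Big).
\end{equation}
Here all $e_i\in\Psi$, and in addition $e_0\in\Theta T\tx\,\Psi$.

Let $\cA$ be the algebra generated by $\ts,\tx,\tz,\tsi,\txi,\tze$, by $\Psi$, by functions of $\tx$ bounded with all their derivatives, by $\tau=\varrho^{-1}\hbar D_{\ttt}$, and by scalars of size $\lessapprox1$. Each of the scales $T,\Theta T,\Theta,\Theta^2$ is $\gtrsim\Theta^2T$, so $[\cA,\cA]\subset\hbar\cA$. For polynomials in the normalized variables, the commutator is $\hbar/i$ times the Poisson bracket, modulo $\hbar^2\cA$.

\subsubsection{Packets}
We say that $f$ is a \emph{packet} of size $\mathcal N$ if $\|Wf\|\lessapprox\mathcal N$ for every product $W$ of the operators
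\[
\frac{X-X_a}\varrho\quad(X=\ts,\tx,\tz,\tsi,\tze),\qquad\frac{\nu(\txi-\txi_a)}\varrho,\qquad\frac{y_1-c}\ell .
\]
Here $(X_a,\txi_a)$ is its center, $c=0$ for a source and $c=y^1_1$ for a target. No boundary condition is imposed on $f$. Tangential packets are defined by omitting $\tx$ and $\txi$. Put $\tilde p=\Theta^{-2}(\xi^2+\rho)$.

\begin{lem}\label{packets}
{\rm(i)} The functions $g_a$, and $g_b$ if $|y^1_1|\lessapprox T$, are tangential packets of size $\mathcal N_0=(h^{1-n}\alpha^{d+1}\Theta)^{1/2}$. The bounds for powers of $(y_1-c)/\ell$ hold for every $y^1$.

{\rm(ii)} Let $g$ be one of them, with normalized center $\lessapprox1$. Up to negligible terms, and allowing $\phi$ to vary in a bounded set, we may replace $\delta_{x_i}\otimes g$ by a sum of packets of size $\mathcal N=\mathcal N_0(\alpha/\nu h)^{1/2}$. Their centers are that of $g$, completed by values $\txi\in(\varrho/\nu)\mathbb Z$, each occurring boundedly many times. At these centers
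\begin{equation}\label{shell}
|\txi|\lessapprox\nu,\qquad|\tilde p|\lessapprox\varrho/\eps .
\end{equation}
\end{lem}
\begin{proof}
(i) The function $k_a$ has norm $O((\alpha/h)^{(n-1)/2})$. It is localized at scale $h/\alpha\lesssim\alpha T$ in $y$ and at scale $\alpha$ in $\eta$. We have $s\in y_1\Psi$ and $z-y'\in y_1\Psi$. Thus all products of the tangential operators above, except those involving $\tsi$, are bounded on $k_a$ up to a factor $\lessapprox1$. The commutators of these operators with $\sigma^w/(\alpha\Theta)$ belong to $\Psi$.

Write $g_a$ as a Schwartz average of $e^{it\sigma^w/h}k_a$ at the time scale $\ell$. Gronwall's lemma gives $\|Wg_a\|\lessapprox\|k_a\|$ for all $W$, the factors $(\tsi-\tsi_a)/\varrho$ being absorbed by $\psi_a$. Lemma~\ref{kato}, with weights at scale $h/\alpha$, gives $\|g_a\|^2\lesssim\frac h{\alpha\ell}\|k_a\|^2\lesssim\mathcal N_0^2$. Iterating $\|Wg_a\|^2\le\|g_a\|\,\|W^*Wg_a\|$ yields $\|Wg_a\|\lessapprox\mathcal N_0$. The same argument applies to $g_b$.

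(ii) Let $E$ be the value of $\rho$ at the center. Then $|E|\lessapprox(\nu\Theta)^2$; this follows from \eqref{taylor} if $\nu\sim1$, and from \eqref{symb} otherwise. Put $w=\alpha\Theta/\eps\lesssim(\nu\Theta)^2$ and
\[
\chi(\xi)=\psi\Big(\frac{\xi^2+E}w\Big),\qquad R(\xi)=\frac{1-\chi(\xi)}{\xi^2+E}.
\]
Let these multipliers act on odd extensions in $x$. Decomposing dyadically in $|\xi^2+E|$ shows that $\chi$ and $wR$ have kernels bounded in $L^1$, with rapid decay beyond the scale $\alpha^{-o(1)}h\nu/\alpha$. This scale is $\lessapprox\varrho\Theta T$.

Let $\mathcal M$ be the set of $L^2_y$-valued measures $f$ on $x\geq 0$ such that $Wf$ has total mass $\lessapprox\mathcal N_0$, for all products $W$ not involving $\txi$. It contains $\delta_{x_i}\otimes g$. It is preserved by $wR$, and also by $(\rho^w-E)/(\alpha\Theta)$ because of \eqref{taylor}. For $f\in\mathcal M$ write
\[
f=\chi f+PRf-(\rho^w-E)Rf .
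\]
After $P$ is absorbed into $K$, the last two terms belong to $\eps\mathcal M$, since $h/T\lesssim\alpha\Theta$. We repeat this a bounded number of times. The last remainder is negligible by \eqref{pair}, as the kernel of $wR$ has $L^2$ norm $O(h^{-1/2})$. Finally, cut $\chi$ into bumps of width $\alpha/\nu$. Their kernels have $L^2$ norm $\lessapprox(\alpha/\nu h)^{1/2}$, and they map $\mathcal M$ to packets as stated.
\end{proof}

By \eqref{pair}, a source packet and a target packet satisfy
\begin{equation}\label{each}
|\langle Kf_a,f_b\rangle|\lessapprox\ell\mathcal N^2=h^{1-n}\alpha^{d+1}/\nu .
\end{equation}
We have to count the active pairs.

\subsection{Propagation}
Let $L=\hbar D_{\ttt}+\Theta^{-2}P$, on $-2\le\ttt\le1$. Define two classes of functions by requiring, for all $B\in\cA$ and uniformly in $\ttt$,
\[
\cV:\ \|Bv\|\lessapprox1,\qquad\qquad\cF:\ \|\Lambda_0BF\|\lessapprox(T/\ell)^{1/2}.
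\]
Note that $\hbar\cF\subset\cV$. We call $v$ \emph{admissible} if it vanishes at $x=0$ and near $\ttt=-2$, and $Lv\in\hbar(\cV+\cF)$. If $v$ is admissible, so is $\tau v$. Our sources are smooth and rapidly decreasing. The solutions are then smooth up to the boundary and have finite moments, which justifies the computations below.

\begin{lem}\label{coarse}
If $v$ is admissible, then $v\in\cV$, and $\|\Lambda_c^{-1}v\|_{L^2_{\ttt}L^2}\lessapprox(\ell/T)^{1/2}$ for all $c$.
\end{lem}
\begin{proof}
The second assertion is Lemma~\ref{kato}. For the first, give $\ts$ the weight $1/m$, give $\tx,\tz,\tze$ the weight $1$, and give $\tsi$ the weight $2$. Let $\cT_k$ consist of the sums of monomials in these operators of weight at most $k$, with coefficients in $\Psi$. Reordering a monomial only creates terms of lower weight. From \eqref{taylor}, and from $\rho-\sigma\in(x-x_0)\Psi$, we get $L-\varrho\tau-\txi^2\in\cT_2$ and
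\[
[L,\ts]\in\hbar\cT_0,\qquad[L,\tz],[L,\tze]\in\hbar\cT_1,\qquad[L,\tsi]\in\hbar\cT_2,\qquad[L,\tx]=-2i\hbar\txi .
\]
Let $N_k(\ttt)$ be the sum of $\|Wv\|$ over the monomials $W$ of weight at most $k$. Let $D_k(\ttt)$ be the sum of $\|\txi Wv\|$ over those of weight at most $k-1$. If $W$ has weight at most $k$, then $\|[L,W]v\|\lesssim\hbar(N_k+D_k)$.

We prove by induction on even $k$ that $N_k+D_k\lessapprox1$ for all admissible $v$. The case $k=0$ is Lemma~\ref{kato}. If $k,k'$ are even, a monomial of weight at most $k+k'$ is, up to order, a product of two monomials of weights at most $k$ and $k'$. Let $W$ have weight at most $k-1$. Since $Wv$ vanishes at $x=0$,
\[
\|\txi Wv\|^2=\langle\txi^2Wv,Wv\rangle\lesssim(N_k+D_k)N_k+\alpha^{-o(1)}N_k .
\]
Here we substituted for $\txi^2$, used $Lv\in\cV$, and split the weight as $k+k$ in the term from $\cT_2$. In the term containing $\tau v$ we split it as $(k-2)+k$ and applied the induction hypothesis to $\tau v$. Thus $D_k\lesssim N_k+\alpha^{-o(1)}$. Lemma~\ref{kato}, applied to the functions $Wv$, now gives
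\[
N_k(\ttt)\lesssim\alpha^{-o(1)}+\int_{-2}^{\ttt}N_k ,
\]
and Gronwall's lemma closes the induction. Higher powers of $\txi$ are eliminated by means of the equation.
\end{proof}

We say that $Z\in\cA$ is \emph{tangent} if $Z=Z'+Z''\txi$, where $Z',Z''$ involve neither $\txi$ nor $\tau$, and $Z''$ vanishes at $x=0$. Such an operator preserves the Dirichlet condition, and it can be moved across a scalar product without boundary terms.

\begin{lem}\label{match}
Let $Z$ be tangent, let $\varrho\lesssim\varrho'\le1$, and suppose that
\[
[L,Z]\in\hbar\varrho'\cA+\hbar\cA L .
\]
Let $f$ be a source packet with center $\lessapprox1$. Suppose that $(Z-c_a)/\varrho'$ maps packets with this center to packets of the same size. Let $f'$ satisfy, with $c=y^1_1$,
\[
\big\|\Lambda_c\big((Z^*-c_b)/\varrho'\big)^jf'\big\|\lessapprox\alpha^{-C}h^{-n/2}\qquad(j\ge0),
\]
where $c_a,c_b$ are real. If $\langle Kf,f'\rangle$ is not negligible, then $|c_a-c_b|\lessapprox\varrho'$.
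\end{lem}
\begin{proof}
Let $Lv=\hbar F$, where $F=(T/\ell)^{1/2}\mathcal N^{-1}\phi((\ttt+1)/\eps)f$. Then $F\in\cF$, because $\hbar\lesssim\varrho\eps$, and $iKf=(T\ell)^{1/2}\mathcal Nv(0)$. Put $Y=(Z-c_a)/\varrho'$. We have $Y^jF\in\cF$, $[Y,\cA]\subset\cA$ and $[L,Y]\in\hbar\cA+\cA L$. By induction,
\[
LY^jv\in\hbar\sum_{i\le j}\cA\,Y^iF+\hbar\sum_{i<j}\cA\,Y^iv .
\]
By Lemma~\ref{coarse}, every $Y^jv$ is therefore admissible. Expand $(c_b-c_a)^j=((Z-c_a)-(Z-c_b))^j$ and move the second factors onto $f'$. The second assertion of Lemma~\ref{coarse} gives
\[
\Big|\frac{c_b-c_a}{\varrho'}\Big|^j(T\ell)^{1/2}\mathcal N\,\|\langle v,f'\rangle\|_{L^2_{\ttt}}\lessapprox\alpha^{-C}h^{1-n}\qquad\text{for all }j.
\]
The case $j=0$ also applies to $\eps D_{\ttt}v$. If $|c_b-c_a|\ggg\varrho'$, the Sobolev inequality in $\ttt$ shows that $\langle Kf,f'\rangle$ is negligible.
\end{proof}

\subsection{Almost conserved quantities}
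\subsubsection{Position of the active packets}
Decompose each source $\delta_{x_0}\otimes g_a$ by Lemma~\ref{packets}, taking $g_a$ itself as the base. Consider an active term $\langle Kf_a,\delta_{x_1}\otimes g_b\rangle$, and remove the Dirac mass by \eqref{dirac}. We apply Lemma~\ref{match} with $\varrho'=1$, first to $y_1/T$ and then to $\tx,\tz,\tsi,\tze$. This shows that $|y^1_1|\lessapprox T$ and that the center of $g_b$ is $\lessapprox1$.

The proof of that lemma also applies to $Z=\ts-\ttt$ with $\varrho'=\eps$ and $c_a=1$, if the last step is performed on $|\ttt|\le\eps$. Indeed $[L,Z]\in\hbar\eps\cA$ and $[Z/\eps,\cA]\subset\cA$. Hence $|\ts_b-1|\lessapprox\eps$, and so $y^1_1\sim T$.

We have
\[
z=y'-y_1\big(\partial_{\eta'}\sigma/\partial_{\eta_1}\sigma+O(y_1)\big).
\]
The map $\eta\mapsto(\sigma,\partial_{\eta'}\sigma/\partial_{\eta_1}\sigma)$ is a diffeomorphism in $\mathcal U$, since $\sigma+1$ is a positive definite quadratic form there. Consequently:
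\begin{equation}\label{twist}
\begin{gathered}
\text{on the fibre over $y^1$ in $\mathcal U$, the quantities $\eta$, $\zeta$ and $s/T$ are}\\
\text{functions of $(\sigma,z/T)$ with uniformly bounded derivatives.}
\end{gathered}
\end{equation}
We extend these functions to all values of their arguments. By \eqref{twist}, the values $\zeta_b$ of all active terms lie within $\lessapprox\Theta$ of one another, and hence so do the values $\zeta_a$. From now on we use a single base, taken from one active term. All active centers are then $\lessapprox1$, and we decompose the targets by Lemma~\ref{packets} as well.

If $\Theta\sim\alpha/\eps$, then $\varrho\sim\eps$ and $\nu\sim 1$. There are $\lessapprox\eps^{-C}$ active pairs, and \eqref{each} gives the required bound. So we assume that the first term in \eqref{Theta} is a small fraction of $\Theta$.

\subsubsection{The curvature is nearly constant}
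Suppose that \eqref{class} holds, and consider the active term which defines the base. Its source and target frequencies lie within $O(\alpha)$ of the support of $\omega$. In the variables $x,\sigma,z,\zeta$, they lie within $\lessapprox\Theta$ of the base point. The values of $T^{j+1}\Theta^{-1}\kappa_j$ at these two points are therefore $\sk^{(j)}(0)$ and $\sk^{(j)}(\ts_b)$, up to errors $\lessapprox T$. Thus \eqref{class} gives
\[
|\sk^{(j)}(\ts_b)-\sk^{(j)}(0)|\lessapprox\eps,\qquad0\le j<m .
\]
Since $\ts_b\sim1$, descending induction on $j$ yields
\[
|\sk^{(j)}(0)|\lessapprox\eps,\qquad1\le j<m .
\]
In this case $\Theta\lll1$, so we can also expand the $e_i$ in \eqref{taylor} to an order at which the remainder lies in $\varrho\cA$. With $\sk_0=\sk(0)$ we obtain, for symbols and for operators,
\begin{equation}\label{model}
\tilde p=p_0+\eps p_1\quad\text{modulo }\varrho\cA,\qquad p_0=\tsi+\txi^2+\sk_0\tx ,
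\end{equation}
where $p_1$ is a polynomial with coefficients $\lessapprox1$.

If instead $T\le\alpha$, then $\sk^{(j)}(0)=O(T)$ for $j\ge1$, and $T\lesssim\varrho$. So \eqref{model} holds with $p_1=0$, directly from \eqref{taylor}.

\subsubsection{The normal form}
\begin{lem}\label{invariants}
There is $\eps_1\lll1$ with the following property. For $X=\tz,\tze,\tsi$ there are smooth functions $Z_X$ such that $Z_X-X$ is $\lessapprox\eps_1$ in $C^2$ on sets of size $\lessapprox1$, and
\begin{equation}\label{conserved}
|Z_X(a)-Z_X(b)|\lessapprox\varrho
\end{equation}
at the centers of all active pairs of packets.
\end{lem}
\begin{proof}
The boundary is $\tx=-\mathsf x_0$, where $\mathsf x_0=x_0/(\Theta T)$. Along a subsequence, one of the following cases occurs.
\begin{itemize}
\item[(F)] $\mathsf x_0\ggg1$: the rays do not reach the boundary.
\item[(G)] $\mathsf x_0\lessapprox1$ and $|\sk_0|\gtrapprox1$: the curvature is nondegenerate.
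\item[(T)] $\mathsf x_0\lessapprox1$ and $|\sk_0|\lll1$: the reflection is transversal.
\end{itemize}
In cases (F) and (G) put $\eps_1=\eps$. In case (T) put $\eps_1=\eps+|\sk_0|$, and move the term $\sk_0\tx$ into the perturbation. In this case \eqref{Theta} forces $|\tsi_a|\sim1$ for all active sources. In all cases $\tilde p=p_0+\eps_1p_1$ modulo $\varrho\cA$.

Modulo $p_0$, any polynomial can be written as $Z'+Z''\txi$ with $Z',Z''$ independent of $\txi$. We claim that the equation
\begin{equation}\label{homol}
H_0Z\equiv g\pmod{p_0},\qquad H_0=\partial_{\ts}+2\txi\partial_{\tx}-\sk_0\partial_{\txi},
\end{equation}
has such a solution for every polynomial $g$, with $Z''=0$ on the boundary in cases (G) and (T). In case (T) we allow negative powers of $\tsi$.

Since $H_0$ is nilpotent on each polynomial and $H_0\ts=1$, one solution is the finite sum
\[
\sum_j\frac{(-1)^j\,\ts^{\,j+1}}{(j+1)!}H_0^jg .
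\]
This settles case (F). In the other cases, let $\beta(\ts)$ be the boundary value of its part $Z''$; the variables $\tsi,\tz,\tze$ are parameters. We must subtract a solution of the homogeneous equation with the same boundary value. In case (T) we take
\[
\txi\,\beta\Big(\ts+\frac{(\tx+\mathsf x_0)\txi}{2\tsi}\Big).
\]
In case (G) we take $\gamma(\ts+\txi/\sk_0)$, with $\gamma$ a polynomial. On the boundary, $\txi^2\equiv\sk_0\mathsf x_0-\tsi$ modulo $p_0$, and the condition on $\gamma$ becomes
\[
\sum_j\frac{(\sk_0\mathsf x_0-\tsi)^j}{(2j+1)!\,\sk_0^{2j+1}}\,\gamma^{(2j+1)}=\beta .
\]
This system is triangular, so it has a polynomial solution. This proves the claim. In every case, coefficients of size $\lessapprox1$ are preserved.

Start from $Z_0=X$ and $B_0=0$ in cases (F) and (G), and use \eqref{homol} to solve successively
\[
\{p_0,Z_j\}=B_jp_0+B_{j-1}p_1-\{p_1,Z_{j-1}\},\qquad1\le j\le J,
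\]
where $\eps_1^J\le\alpha$. In case (T) start from $Z_0=\tsi^MX$ instead. The $J$ steps lower the power of $\tsi$ by an amount independent of $M$, so all $Z_j$ and $B_j$ are polynomials if $M$ is a large even integer. The sums $Z=\sum\eps_1^jZ_j$ and $B=\sum\eps_1^jB_j$ satisfy
\[
\{p_0+\eps_1p_1,Z\}=B(p_0+\eps_1p_1)+O(\alpha),
\]
where the error is $\alpha$ times a polynomial with coefficients $\lessapprox1$.

Quantize $Z$ with $\txi$ on the right. It is tangent in cases (G) and (T). In case (F) we multiply $Z''$ by a cutoff $\chi(\tx/\mathsf x_0)$, with $\chi=1$ near $0$ and supported in $(-\frac12,\frac12)$. This changes $Z$ by an element of $\alpha\cA$, since $1-\chi$ is divisible by any power of $\tx/\mathsf x_0$. As $\Theta^{-2}P=L-\varrho\tau$, we obtain
\[
[L,Z]\in\hbar\varrho\cA+\hbar\cA L .
\]
On a packet, $Z$ and $Z^*$ differ from the value of $Z$ at the center by $O(\varrho)$, in the sense required by Lemma~\ref{match}. Only the variable $\txi$ needs comment, as its spread is $\varrho/\nu$. By \eqref{height}, either $\nu\sim1$, or we are in case (G) or (T) and $|Z''|\lessapprox\nu$ at the centers. Lemma~\ref{match} now gives \eqref{conserved}.

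It remains to remove the factor $\tsi^M$ in case (T). There \eqref{conserved} for $X=\tsi$ gives $|\tsi_b|\sim1$. We replace $Z_{\tsi}$ by $Z_{\tsi}^{1/(M+1)}$, and the other $Z_X$ by $Z_XZ_{\tsi}^{-M/(M+1)}$. We then cut off $Z_X-X$ outside the region $|\tsi|\sim1$.
\end{proof}

\subsection{End of the proof of Proposition \ref{kernel}}
A source center is determined by $(\txi_a,\tsi_a,\tze_a)$. By \eqref{twist}, a target center is determined by $(\txi_b,\tsi_b,\tz_b)$ up to $O(\varrho/\eps)$. Only $\lessapprox\eps^{-C}$ packets have a given $\txi$ and have their other parameters in a given ball of radius $\lessapprox\varrho/\eps$.

For an active pair we have the two equations \eqref{shell}, and the equations \eqref{conserved} for $X=\tz$ and $X=\tze$. Up to errors $\lessapprox\varrho/\eps$, they form a perturbation, of size $\lessapprox\eps_1$ in $C^2$, of the triangular system
\[
\tsi_a=-\txi_a^2,\qquad\tsi_b=-\txi_b^2-\sk_0\tx_1,\qquad\tz_b=0,\qquad\tze_a=\tze_b(\tsi_b,\tz_b).
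\]
Cut off the perturbation outside a ball of radius $\lessapprox1$ containing all active centers. By the implicit function theorem, $(\txi_a,\txi_b)$ then determines the other parameters up to $\lessapprox\varrho/\eps$. The remaining equation \eqref{conserved}, for $X=\tsi$, becomes
\begin{equation}\label{Phi}
|\Phi(\txi_a,\txi_b)|\lessapprox\varrho/\eps,\qquad\Phi=\txi_a^2-\txi_b^2-\sk_0\tx_1+o(1)\quad\text{in }C^2(\R^2).
\end{equation}

We count the points of $(\varrho/\nu)\mathbb Z^2$ of norm $\lessapprox\nu$ which satisfy \eqref{Phi}. The map $\nabla\Phi$ is bi-Lipschitz, so there are $O(\nu^2/\varrho)$ lattice points with $|\nabla\Phi|\le\sqrt\varrho$.

For dyadic $R\ge\sqrt\varrho$, the points with $|\nabla\Phi|\sim R$ lie in a disc of radius $O(R)$, and at each of them one partial derivative of $\Phi$ is $\gtrsim R$ in modulus. The function $\Phi$ is convex or concave in the corresponding variable. When the other variable is fixed, \eqref{Phi} therefore confines this one to two intervals of length $\lessapprox\varrho/(\eps R)$. Since $\varrho\lesssim\nu^2$, the number of such points is
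\[
\lessapprox\Big(1+\frac{\nu\min(R,\nu)}\varrho\Big)\Big(1+\frac\nu{\eps R}\Big)\lesssim\frac{\nu^2}{\eps\varrho}.
\]
There are $O(\log\frac1\alpha)$ values of $R$. Hence there are $\lessapprox\eps^{-C}\nu^2/\varrho$ active pairs. By \eqref{each}, their total contribution is
\[
\lessapprox\eps^{-C}h^{1-n}\,\frac{\alpha^{d+1}}\nu\cdot\frac{\nu^2}\varrho=\eps^{-C}h^{1-n}\alpha^d\,\nu\Theta\le\eps^{-C}h^{1-n}\alpha^d\theta .
\]
Summing over $\Theta$ proves Proposition~\ref{kernel}, and with it Theorems~\ref{th2} and~\ref{th1}.\qed

\end{document}
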